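\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\A}{\mathbf{a}}
\newcommand{\oA}{\overline{\mathbf{a}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Rs}{\mathsf{R}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
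\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Convergence of the maximum of the Gaussian free field\\ on all supercritical planar percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Gaussian free field in a square of side $N$ on the infinite cluster of bond percolation on $\Z^2$, with i.i.d.\ uniformly elliptic conductances on the open edges. Schweiger and Zeitouni showed that the centered maximum converges in law if $p$ is close to $1$. We prove convergence for every $p>1/2$, with no further assumption. The limit is a Gumbel law, shifted by the logarithm of the mass of a Liouville measure with parameter $\gamma\in(0,2]$. This parameter is determined by the homogenized conductance $\oA$ and by a tail exponent $\kappa$ of the effective resistance. One argument covers the cases $\kappa>4\pi\oA$ and $\kappa<4\pi\oA$ as well as the critical case between them. The centering of the homogeneous lattice is correct whenever $\kappa>4\pi\oA$, and this threshold is sharp.
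\end{abstract}

\section{Introduction and statement of results}
\subsection{Overview}
The centered maximum of the discrete Gaussian free field (GFF) in a planar box is tight \cite{BZ12} and converges in law \cite{BDZ16}. The limit is described by the critical Liouville measure \cite{BL20}, and the convergence extends to many fields whose covariance is logarithmic up to a uniformly bounded error \cite{DRZ17}. On a percolation cluster there is no such uniform bound. A box of side $N$ contains dead ends with length of order $\log N$, and these change the variance at leading order \cite{A15}.

We work in the setting of \cite{SZ24}. Under $\PP$, the conductances $\A(e)$ of the edges of $\Z^2$ are i.i.d.\ with values in $\{0\}\cup[\Lambda^-,\Lambda^+]$, where $0<\Lambda^-\le\Lambda^+<\infty$. An edge is open if $\A(e)>0$. We always assume that
\[p:=\PP(\A(e)>0)>1/2,\]
and write $\CC_\infty$ for the infinite open cluster. Let $\Delta_\A u(v)=\sum_{v'\sim v}\A(\{v,v'\})(u(v')-u(v))$, and let $\oA>0$ be the homogenized coefficient of this operator. For a bounded set $V$, let $G_V$ be the Green's function of $-\Delta_\A$ on $V\cap\CC_\infty$ with zero values outside $V$. Given an open square $D$, we denote by $\varphi^{ND}$ the centered Gaussian field on $ND\cap\CC_\infty$ with covariance $2\pi\oA\,G_{ND}$. This is the GFF on the cluster, multiplied by $\sqrt{2\pi\oA}$. For $D=(0,1)^2$ we write $\varphi^N$.

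Schweiger and Zeitouni \cite[Theorems 1.2 and 1.9]{SZ24} proved that if $p$ is close enough to $1$, in terms of $\Lambda^+/\Lambda^-$, then for almost every $\A$
\begin{equation}\label{e:SZ}
\max_v\varphi^N_v-\Big(2\log N-\frac34\log\log N\Big)\quad\text{converges in law.}
\end{equation}
They asked what happens in the rest of the supercritical range \cite[Question 1.10]{SZ24}. We show that, with a suitable centering, the maximum always converges.

To describe the limit, let $h$ be the continuum GFF in $D$ with zero boundary values and covariance $-\log|x-x'|+O(1)$. Let $h_s(x)$ be its average over the circle of radius $\e^{-s}$ around $x$. The Liouville measures are
\begin{equation}\label{e:LQG}
Z^D_\gamma=\lim_{s\to\infty}\e^{\gamma h_s(x)-\gamma^2s/2}\ud x\quad(0<\gamma<2),\qquad
Z^D_2=\lim_{s\to\infty}(2s-h_s(x))\,\e^{2h_s(x)-2s}\ud x .
\end{equation}
These limits exist weakly in probability, and so does the limit of $\sqrt s\,\e^{2h_s(x)-2s}\ud x$. Almost surely $Z^D_\gamma$ is finite, charges every open set, and does not charge a given Lebesgue null set. See \cite{DS11,Be17} for $\gamma<2$, and \cite{DRSV14} and \cite[Theorem 1.1 and Section 2]{P18} for $\gamma=2$.

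\begin{theorem}\label{t:main}
Let $D=(0,1)^2$. For every $p>1/2$ and every law $\PP$ as above, there are a number $\gamma\in(0,2]$ and a deterministic sequence $(m_N)$ such that, for $\PP$-almost every $\A$ and all $t\in\R$,
\[\lim_{N\to\infty}\pp\Big(\max_v\varphi^N_v\le m_N+t\Big)=\E\exp\big(-\e^{-\gamma t}Z^D_\gamma(D)\big).\]
\end{theorem}

\subsection{The excess resistance and the parameter $\gamma$}
For $v\in\CC_\infty$ define the excess resistance
\[\T_v=\lim_{R\to\infty}\Big(G_{\{u:|u-v|<R\}}(v,v)-\frac{\log R}{2\pi\oA}\Big).\]
The limit exists by \cite{DG21}; see Section \ref{s:green}. Its upper tail has an exponential rate.

\begin{theorem}\label{t:rate}
The limit
\[\kappa=\lim_{t\to\infty}-\frac1t\log\PP(0\in\CC_\infty,\ \T_0\ge t)\]
exists in $(0,\infty]$, and it is finite if and only if $p<1$. There is an absolute constant $c>0$ such that $\kappa\ge c\Lambda^-\log\frac1{1-p}$ for $p\ge1-c$.
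\end{theorem}

The following result contains Theorem \ref{t:main}.

\begin{theorem}\label{t:full}
Let $D=(0,1)^2$ and $\gamma=\min\{2,\sqrt{\kappa/(\pi\oA)}\}$. There is a deterministic sequence
\begin{equation}\label{e:mN}
m_N=\Big(\frac2\gamma+\frac\gamma2+o(1)\Big)\log N
\end{equation}
such that, for $\PP$-almost every $\A$ and every continuous $f\colon\overline D\to\R$,
\begin{equation}\label{e:full}
\lim_{N\to\infty}\pp\big(\varphi^N_v\le m_N+f(v/N)\ \text{for all }v\big)=\E\exp\Big(-\int_D\e^{-\gamma f}\ud Z^D_\gamma\Big).
\end{equation}
If $\kappa>4\pi\oA$, one can take $m_N=2\log N-\frac34\log\log N+b_*$ with a constant $b_*$.
\end{theorem}

Thus \eqref{e:SZ} holds if $\kappa>4\pi\oA$ and fails if $\kappa<4\pi\oA$. This is the threshold suggested by the heuristic discussion of assumption (B.1) in \cite{SZ24}. Theorem \ref{t:full} also covers $\kappa=4\pi\oA$, without any information on the subexponential corrections to the tail of $\T_0$. All three cases occur, and we obtain the following answers to \cite[Question 1.10]{SZ24}.

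\begin{corollary}\label{c:ex}
\begin{enumerate}
\item[(i)] For unit conductances and $p=0.99$ we have $\gamma<2$. In particular \eqref{e:SZ} does not extend to all $p>1/2$.
\item[(ii)] There are laws with $\kappa=4\pi\oA$.
\item[(iii)] For $\Lambda\ge1$, let $p_\Lambda\ge1/2$ be minimal such that \eqref{e:SZ} holds for all laws with $\Lambda^+/\Lambda^-\le\Lambda$ and $p>p_\Lambda$. Then $\e^{-C\Lambda}\le1-p_\Lambda\le\e^{-c\Lambda}$, with absolute constants $c,C>0$.
\end{enumerate}
\end{corollary}

Two points remain unresolved. We do not determine the sign of $\kappa-4\pi\oA$ for every $p$. Also, when $\kappa\le4\pi\oA$ our $m_N$ solves an equation involving the field in one small box (Section \ref{s:center}), and we evaluate only its leading term. A long dead end resembles a self-avoiding walk with self-attraction (cf.\ \cite{HH19}), so we expect the next term to depend on the fine asymptotics of such a polymer.

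\begin{question}
For unit conductances, is $\{p:\kappa<4\pi\oA\}$ an interval with left endpoint $1/2$? What is the second term of $m_N$ for these $p$?
\end{question}

\subsection{Outline of the proofs}
As in \cite{BDZ16}, we split the field into a coarse field and independent fine fields in boxes. Our boxes have side $N^{o(1)}$, but they are large enough for the Green's function asymptotics of Dario and Gu \cite{DG21} to hold in all of them. The coarse field can then be replaced by that of the continuum GFF, and the environment enters only through the fine fields.

We never compute the tail of the maximum of a fine field. We treat it as an unknown function of the coarse field, and prove a law of large numbers which is uniform in that function (Lemma \ref{l:lln}). The function affects the limit through a single number, and $m_N$ is chosen to make this number equal to one. The law of large numbers uses a truncated second moment, as in \cite{Be17,P18}, and is related to the limit theorems for level sets in \cite{BL19,BGL20}. It applies only if the coarse field at the maximizer is well below its own maximum. We get this from a Cameron--Martin shift that preserves the maximizer (Lemma \ref{l:argmax}).

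That an exponential rate should determine the limit law, though not the centering, is suggested by Bramson's theorem on the KPP equation with general initial data \cite{Br83}. Three analogous regimes appear for branching random walks with a perturbed last generation \cite{BG21,Ko23,GM24}.

Theorem \ref{t:rate} is proved in Section \ref{s:rate}, which uses only Theorem \ref{t:DG} and \eqref{e:diag} from the earlier sections. The difficulty is that traps cannot simply be concatenated, since the deepest point of a trap may be inaccessible. We cut a trap along level sets of the voltage, which also underlie the resistance bounds of \cite{BK05,SZ24}. We then locate a piece whose resistance is large compared with its entropic cost, and rewire copies of this piece in series.

\subsection{Notation and conventions}
We write $\PP,\EE$ for the environment, and $\pp,\E$ for Gaussian fields in a fixed environment. The constants $c,C$ are positive, may depend on $\PP$, and may vary between occurrences. We write $p_s$ for the centered Gaussian density of variance $s$.

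Multiplying all conductances by a constant multiplies $\oA$ and $\kappa$ by that constant and leaves $\varphi^{ND}$ unchanged. Except in the proof of Corollary \ref{c:ex}, we therefore assume
\[2\pi\oA=1,\qquad\text{so that}\qquad\gamma^2/2=\kappa\wedge2 .\]

\section{An approximating field and its maximizer}\label{s:approx}
In this section and the next, $D$ is $(0,1)^2$ or $(-1,2)^2$, the set $U\subset D$ is a finite union of closed rectangles, and $f$ is a Lipschitz function on $\overline D$. We fix a compact neighborhood $U'\subset D$ of $U$ and an integer $s_0\ge1$ with $\e^{-s_0}<\dist(U',\partial D)$. Constants may depend on these sets and on bounds for $|f|$ and its Lipschitz constant. We assume that $N$ is large, take an integer $L$, and put
\begin{equation}\label{e:param}
\begin{gathered}
n=\log N,\qquad \ell=\log L\in[n^{1/10},n^{1/3}],\qquad K=n-\ell,\\
\delta=1/\log\ell,\qquad r=\ell^{1/3},\qquad\tau=\exp(-\ell^{1/4}),\qquad w=\ell^{1/5}.
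\end{gathered}
\end{equation}

\subsection{Green's functions}\label{s:green}
Our only input from homogenization is the next result. The function $\g$ is the Green's function of \cite{DG21}, minus the random constant in its expansion.

\begin{theorem}[{\cite[Theorem 2]{DG21}}]\label{t:DG}
There are $s_*\in(0,1]$ and random variables $\Rs_v\ge1$ with $\PP(\Rs_v\ge R)\le C\exp(-cR^{s_*})$ such that the following holds almost surely. For every $v\in\CC_\infty$ there is a function $\g(\cdot,v)$ on $\CC_\infty$ with $-\Delta_\A\g(\cdot,v)=\I_{\{v\}}$ and
\[\big|\g(u,v)+\log|u-v|\big|\le C|u-v|^{-1/2}\qquad\text{for }|u-v|\ge\Rs_v .\]
\end{theorem}

The maximum principle, applied to $G_V(\cdot,v)-\g(\cdot,v)$, shows that $\T_v=\g(v,v)$. It also shows that if $V$ contains the disc of radius $\Rs_v$ around $v$, then
\begin{equation}\label{e:diag}
\log\dist(v,V^c)-C\le G_V(v,v)-\T_v\le\log\diam V+C .
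\end{equation}

If $\kappa\le2$, put $\beta=\gamma$. If $\kappa>2$, fix $\beta>2$ with $\beta^2/2<\kappa$. Let $\rho=n^{2/s_*}$. We call $\A$ \emph{good} at scale $N$ if two conditions hold. First, in $[-5N,5N]^2$ all $\Rs_v$ and all diameters of finite clusters are at most $\rho$, and every point is within distance $\rho$ of $\CC_\infty$. Second,
\begin{equation}\label{e:moment}
\sum_{v\in\CC_\infty\cap[-5N,5N]^2}\e^{\beta^2\T_v/2}\le N^2\e^{\omega_N}.
\end{equation}
Here $\omega_N=3\log n$ if $\kappa>2$, and $\omega_N=o(n)$ is a suitable deterministic sequence if $\kappa\le2$.

Almost surely $\A$ is good at all large scales. The first condition follows from Theorem \ref{t:DG}, standard exponential bounds \cite[Chapters 8 and 11]{G99} and the Borel--Cantelli lemma. For the second, Theorem \ref{t:rate} shows that eventually all $\T_v$ in the sum are at most $Cn$. It also shows that $\EE[\e^{\beta^2(\T_0\wedge Cn)/2};0\in\CC_\infty]$ is $\e^{o(n)}$, and is bounded if $\kappa>2$. Now use Markov's inequality with an extra factor $n^2$ along powers of two, and the monotonicity of the sum in $N$.

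For a square $Q$, write its continuum Green's function as $-\log|u-v|+H_Q(u,v)$.

\begin{lemma}\label{l:green}
Let $\A$ be good, and let $Q\subset[-3N,3N]^2$ be an open square with integer corners and side $S\ge L$. If $u,v\in Q\cap\CC_\infty$ and $\dist(v,\partial Q)\ge\delta S$, then
\[|G_Q(u,v)-\g(u,v)-H_Q(u,v)|\le L^{-1/3}.\]
\end{lemma}
\begin{proof}
By Schwarz reflection of the Green's function, $H_Q(\cdot,v)-\log S$ extends harmonically to the $\delta S/2$-neighborhood of $Q$, where it is bounded by $C/\delta$. Multiply it by a smooth cutoff that equals $1$ on the $\delta S/4$-neighborhood and vanishes outside the $\delta S/3$-neighborhood. The product is the logarithmic potential of a multiple of its Laplacian. Hence
\[H_Q(u,v)=\log S-\int\log|u-z|\,\mu(\mathrm dz),\qquad u\in\overline Q,\]
where $\mu$ has total variation at most $C\delta^{-2}$ and is supported at distance at least $\delta S/4$ from $Q$.

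Let $z^*$ be a point of $\CC_\infty$ nearest to $z$. The function $\tilde H=\log S+\int\g(\cdot,z^*)\mu(\mathrm dz)$ is $\Delta_\A$-harmonic in $Q\cap\CC_\infty$. By Theorem \ref{t:DG}, it differs from $H_Q(\cdot,v)$ by at most $C\rho\delta^{-3}S^{-1/2}$ on $\overline Q\cap\CC_\infty$. So $G_Q(\cdot,v)-\g(\cdot,v)-\tilde H$ is $\Delta_\A$-harmonic, with boundary values $O(\rho\delta^{-3}S^{-1/2})$. The maximum principle gives the claim.
\end{proof}

\subsection{Construction of the approximating field}
Fix an offset $o\in\{0,\dots,L-1\}^2$ and consider the boxes $o+Lz+(0,L)^2$, $z\in\Z^2$. We write $B_x$ for the box with center $Nx$. Its \emph{core} consists of its points at distance at least $\delta L$ from $\partial B_x$. Let $\X$ index either the boxes contained in $NU$, or the boxes that meet $NU$. All estimates below are uniform in these choices. Note that $|\X|\le C\e^{2K}$.

Let $\psi$ be, independently in each box, the GFF with conductances $\A$ and zero boundary values on the vertices that are joined to $\partial B_x$ by an open path. Let $\cS_x$ be the set of those vertices which lie in the core. Put $\cS=\bigcup_{x\in\X}\cS_x$ and $\sigma_v^2=\Var\psi_v$, and write $x_v=x$ for $v\in\cS_x$. The laws of $\psi$ in different boxes depend on disjoint sets of edges.

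If $\A$ is good, then $\cS_x$ is the intersection of the core with $\CC_\infty$, and
\begin{equation}\label{e:sigma}
\ell-C\log n\le\sigma_v^2\le\ell+\T_v+C,\qquad v\in\cS.
\end{equation}
The upper bound is \eqref{e:diag}. For the lower bound, pick $u\in\CC_\infty$ with $\rho\le|u-v|\le3\rho$, and use $G_{B_x}(v,v)\ge G_{B_x}(u,v)$ and Lemma \ref{l:green}.

Let $h$ be an independent continuum GFF in $D$, and let $\Phi_x(v)$ be the value at $v/N$ of the harmonic part of $h$ in $B_x/N$. Our approximating field is
\[\xi_v=\Phi_{x_v}(v)+\psi_v,\qquad v\in\cS .\]

\begin{lemma}\label{l:compare}
If $\A$ is good, then for every $a\in\R^{\cS}$,
\[\pp(\xi\le a-\tfrac1n\text{ on }\cS)-\tfrac1n\le\pp(\varphi^{ND}\le a\text{ on }\cS)\le\pp(\xi\le a+\tfrac1n\text{ on }\cS)+\tfrac1n .\]
\end{lemma}
\begin{proof}
The covariance of $\xi$ is $G_{B_x}+H_{ND}-H_{B_x}$ within a box $B_x$. Between different boxes it is $-\log|u-v|+H_{ND}(u,v)$, and there $|u-v|\ge\delta L$. By Lemma \ref{l:green} and Theorem \ref{t:DG}, it differs from $G_{ND}$ by at most $CL^{-1/3}$.

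We now use Gaussian interpolation as in \cite{CCK15}. The function $z\mapsto n^{-3}\log\sum_v\e^{n^3(z_v-a_v)}$ is within $Cn^{-2}$ of $\max_v(z_v-a_v)$. Compose it with a smooth step function of width $1/(2n)$. The absolute values of the second derivatives of the result sum to at most $Cn^4$. So its expectations under the two fields differ by at most $Cn^4L^{-1/3}\le1/n$.
\end{proof}

Let $\DD_s(x)$ be the disc of radius $\e^{-s}$ around $x$, and let $\F_{s,x}$ be generated by $h$ outside this disc. Given $\F_{j,x}$, the process $(h_s(x))_{s\ge j}$ is a Brownian motion. Note that the closure of $B_x/N$ lies in $\DD_K(x)$.

In $\DD_{K-w}(x)$ write $h=\mathfrak h+\hat h$, where $\mathfrak h$ is harmonic and $\hat h$ is a zero boundary GFF independent of $\F_{K-w,x}$. Let $W_x(v)$ be the value at $v/N$ of the harmonic part of $\hat h$ in $B_x/N$, minus $\hat h_K(x)$. Up to translation, $W_x$ is distributed as a random function $W$ whose law depends only on $L$. For $K-w\le s\le K$, the covariance of $\hat h$ with $\hat h_s(x)$ is constant on $\DD_K(x)$. Hence
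\begin{equation}\label{e:indep}
W_x\text{ is independent of }\F_{K-w,x}\vee\sigma(h_s(x):s_0\le s\le K).
\end{equation}
At distance at least $\delta L/2$ from the boundary of the box, $W$ has variance at most $\log(C/\delta)$. Let $\|W\|$ be the supremum of $|W|$ over the core. By the mean value property, $\|W\|^2$ is at most $C\delta^{-2}$ times the average of $W^2$ over the former set. Jensen's inequality then gives
\begin{equation}\label{e:W}
\pp(\|W\|\ge t)\le C\exp(-c\delta^3t^2).
\end{equation}
Put
\[\hat\xi_v=h_K(x_v)+W_{x_v}(v)+\psi_v .\]
The three summands are independent. The difference $\xi_v-\hat\xi_v=\mathfrak h(v/N)-\mathfrak h(x_v)$ has variance at most $C\e^{-2w}$, so a union bound yields
\begin{equation}\label{e:err}
\pp\big(\max_{\cS}|\xi-\hat\xi|>1/n\big)\le1/n .
\end{equation}

We also need a quantitative form of a standard barrier estimate; compare \cite[Section 2]{P18}.

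\begin{lemma}\label{l:barrier}
For $A\ge1$, the event $\mathcal B_A=\{|h_s(x)|<2s+A\text{ for all }x\in U',\ s\ge s_0\}$ has probability at least $1-C\e^{-A}$.
\end{lemma}
\begin{proof}
Let $\tilde h$ be the whole-plane GFF with zero average on the circle of radius $10$ around $0$. Inside this circle its covariance is $\log(10/|x-x'|)$. In $D$ it is the sum of $h$ and a Gaussian harmonic function, whose supremum over $U'$ has Gaussian tails. By symmetry, it is enough to show that $\tilde Y_s(x)=2s+2A/3-\tilde h_s(x)$ is positive for all $x\in\overline D$ and $s\ge0$, with probability $1-C\e^{-A}$. For $s\le2$ this follows from the Borell--TIS inequality.

Suppose that positivity holds for all $s\le j+1$, where $j\ge1$ is an integer, but fails at some $(x,s)$ with $s\le j+2$. Take $x'$ in a fixed $\e^{-j-1}$-net of $\overline D$ with $|x-x'|\le\e^{-j-1}$. Then $\tilde Y(x')>0$ on $[0,j]$, and
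\[\tilde Y_j(x')\le O:=\sup\{\tilde h_s(x)-\tilde h_j(x'):|x-x'|\le\e^{-j-1},\ j+1\le s\le j+2\}.\]
The variable $O$ is independent of $(\tilde h_s(x'))_{s\le j}$. By scaling its law does not depend on $j$ or $x'$, and it has Gaussian tails. The process $\tilde Y(x')$ is a Brownian motion with drift $2$. When killed at $0$, its transition density from $z$ to $z'$ in time $j$ is at most $Czz'j^{-3/2}\e^{2(z'-z)-2j}$. So the event above has probability at most
\[Cj^{-3/2}\e^{-2j}\,\E\big[|\tilde Y_0(x')|\e^{-2\tilde Y_0(x')}\big]\le Cj^{-3/2}\e^{-2j}\e^{-A}.\]
Sum over the $C\e^{2j}$ points of the net and over $j$.
\end{proof}

\subsection{Choice of the centering}\label{s:center}
For $z\in\R$ and a deterministic function $W$ on the core, let
\[q_x(z,W)=\pp\big(\psi_v+W(v)>z\text{ for some }v\in\cS_x\big),\qquad F(z,W)=\EE\,q_x(z,W).\]
The function $F$ depends on $L$ but not on $N$ or $x$. It is nondecreasing in $W$. In $z$ it is continuous and nonincreasing, and it tends to $0$ as $z\to\infty$.

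Put $\mathsf m=2K-\frac34\log K$. We describe the coarse field in $B_x$ by its deficit
\[y_x=\mathsf m+f(x)-h_K(x).\]
Given $b\in\R$, let $m=\mathsf m+b$. Then $\hat\xi_v>m+f(x)$ at $v\in\cS_x$ if and only if $\psi_v+W_x(v)>b+y_x$. To a deficit $y$ we attach the slope $\theta=\theta(y)=(\mathsf m-y)/K$ and the weight
\begin{equation}\label{e:weight}
\varpi(y)=2(2-\theta)\,\e^{2K}p_K(\theta K)=\sqrt{2/\pi}\;\bar y\,\e^{2y-\bar y^2/(2K)},\qquad\bar y=y+\tfrac34\log K .
\end{equation}
Given also an interval $I=[y_-,y_+]$ with $y_-\ge r$, let $I'=[y_--3y_-^{2/3},y_+]$ and
\begin{equation}\label{e:Xi}
\Xi(y,W)=\I\{y\in I',\ \|W\|\le y^{2/3}\}\,\big(F(b+y,W)\wedge\tau\big),\qquad\nu(\mathrm dy)=\E\,\Xi(y,W)\,\varpi(y)\ud y .
\end{equation}
By \eqref{e:W}, $\pp(\|W\|\le y^{2/3})\ge1/2$ for $y\in I'$. We now choose $I$ and $b$. The choices do not depend on $\A$, $D$, $U$ or $f$.

\medskip\noindent\emph{The case $\kappa\le2$.} Take $L=\lceil\exp(n^{1/4})\rceil$ and $T=(2/\gamma^2-1/2)n$. By Theorems \ref{t:rate} and \ref{t:DG} and by \eqref{e:diag}, a central vertex $v$ of $B_x$ satisfies $v\in\cS_x$ and $\sigma_v^2\ge T$ with probability at least $\e^{-\gamma^2T/2-o(n)}$. After enlarging $\omega_N=o(n)$, we thus have
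\[F(\gamma T,0)\ge\e^{-\gamma^2T-\omega_N}=\e^{-(2-\gamma^2/2)n-\omega_N}.\]
Let $\eta=\max\{(\omega_N/n)^{1/2},n^{-1/4}\}$ and
\[I=\{y\ge r:|\theta(y)-\gamma|\le\eta^{1/3}\}.\]
Define $y_0$ by $\theta(y_0)=\gamma-\eta$. On $[y_0,y_0+1]\subset I$ we have $\varpi\ge\exp((2-\gamma^2/2)n+\gamma\eta n/2)$. So for $b=\gamma T-y_0-2n^{2/3}$ we get $\nu(\R)\ge\frac12\tau\e^{\gamma\eta n/2-\omega_N}>1$. By continuity there is a larger $b$ with $\nu(\R)=1$, and we fix it. Then
\begin{equation}\label{e:mlow}
m\ge(\gamma-\eta)K+\gamma T-2n^{2/3}\ge(2/\gamma+\gamma/2-2\eta)n .
\end{equation}

\medskip\noindent\emph{The case $\kappa>2$.} Here $L$ is arbitrary subject to \eqref{e:param}. Take $I=[r,\ell^{4/3}]$, and let $b=b(L)\ge-2r$ solve
\[\sqrt{2/\pi}\int\E\,\Xi(y,W)\,y\,\e^{2y}\ud y=1 .\]
A solution exists: since $F(0,0)\ge c$, the interval $[r,r+1]$ contributes at least $c\tau\e^{2r}>1$ when $b=-2r$. This equation does not involve $N$. By \eqref{e:weight} we have $\nu(\R)=1+O(n^{-1/40})$.

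\medskip
In both cases we let $k$ be a large integer such that
\begin{equation}\label{e:k}
k\le\log\ell\quad\text{and}\quad|\theta(y)-\gamma|\le k^{-2}\text{ on }I',\qquad\text{and we put }A=\sqrt{\log k}.
\end{equation}
We can let $k\to\infty$ as $N\to\infty$. If $\kappa>2$, the second condition follows from the first. Our error terms will be $O(\e^{-A})$. Note that $\e^{CA}k^{-c}=O(\e^{-A})$ for all $c,C$, and that $\nu(\R)=1+O(1/k)$.

The truncation at $\tau$ has no effect on the smaller interval $I$.

\begin{lemma}\label{l:trunc}
If $y\in I$ and $\|W\|\le y^{2/3}$, then $F(b+y,W)\le\tau$.
\end{lemma}
\begin{proof}
Otherwise monotonicity gives $F(b+y_--y_-^{2/3},0)>\tau$. It follows that $\Xi(y',W')=\tau$ whenever $y'\in I'$, $y'\le y_--2y_-^{2/3}$ and $\|W'\|\le y'^{2/3}$. On $I'$ we have $\bar y\le2K$ and $y\ge r/2$, so $\varpi\ge\e^{r/4}$. Hence $\nu(\R)\ge\frac12\tau\e^{r/4}>2$, a contradiction.
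\end{proof}

\subsection{The coarse field at the maximizer}
Call $x\in\X$ \emph{regular} if $y_x\in I$ and $\|W_x\|\le y_x^{2/3}$. Let $v^*$ be the almost surely unique maximizer of $\xi_v-f(x_v)$ over $\cS$, and let $x^*=x_{v^*}$.

\begin{lemma}\label{l:argmax}
If $\A$ is good, then $\pp\big(\hat\xi_{v^*}>m+f(x^*),\ x^*\text{ is not regular}\big)\le C\e^{-A}$.
\end{lemma}
\begin{proof}
\emph{Step 1: The slope.}
Let $\kappa\le2$. Under the measure tilted by $\e^{\gamma h_K(x)}$, the variable $h_K(x)$ has mean $\gamma K+O(1)$ and variance $K+O(1)$. By \eqref{e:sigma}, \eqref{e:moment} and \eqref{e:mlow}, the expected number of $v$ with $\hat\xi_v>m+f(x_v)$ and $|\theta(y_{x_v})-\gamma|>\eta^{1/3}$ is therefore at most
\[\delta^{-C}\sum_{v\in\cS}\exp\Big(-\gamma m+\frac{\gamma^2}2(n+\T_v)-\frac{\eta^{2/3}n}3\Big)\le\exp\Big(5\eta n-\frac{\eta^{2/3}n}3\Big)\le\frac1n .\]
Let $\kappa>2$. If $\hat\xi_v>m+f(x_v)$ and $y_{x_v}>\ell^{4/3}$, then
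\[\exp\Big(2\big(\hat\xi_v-m-f(x_v)\big)+(\beta-2)\big(\psi_v+W_{x_v}(v)-b-\ell^{4/3}\big)\Big)\ge1 .\]
We have $b\ge-2r$ and $m\ge2n-3\ell$. By \eqref{e:sigma} and \eqref{e:moment}, the expectations of the left side sum to at most $\exp(C\ell-(\beta-2)\ell^{4/3})\le1/n$.

\emph{Step 2: The oscillation.}
Since $\E\e^{2h_K(x)}\le C\e^{2K}$, we have
\begin{equation}\label{e:ytail}
\pp(y_x\le t)\le Cn^{3/2}\e^{2t-2K}.
\end{equation}
By \eqref{e:indep} and \eqref{e:W}, the expected number of $x$ with $y_x\ge r$ and $\|W_x\|>y_x^{2/3}$ is thus at most $Cn^{3/2}\sum_{i\ge r-1}\exp(2i-c\delta^3i^{4/3})\le1/n$.

\emph{Step 3: Repulsion.}
It remains to bound $\pp(y_{x^*}<r)$. By \eqref{e:ytail}, the expected number of $v$ with $y_{x_v}\le r$ and $\psi_v^2/(2\sigma_v^2)\ge2\ell+3r$ is at most $Cn^{3/2}\e^{-r}\le1/n$. If $\psi_v^2/(2\sigma_v^2)<2\ell+3r$, then $\psi_v/\sigma_v^2\le2+Cr/\ell$ by \eqref{e:sigma}. Together with Lemma \ref{l:barrier}, this gives $\pp(y_{x^*}<r)\le C\e^{-A}+\sum_v\pp(E_v)$, where
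\[E_v=\big\{v^*=v,\ |y_{x_v}|\le r,\ |h_{s_0}(x_v)|\le r,\ \psi_v/\sigma_v^2\le2+Cr/\ell\big\}.\]
Fix $v$, and let $x=x_v$. Let $\chi$ be the covariance of $h$ with $(h_K(x)-h_{s_0}(x))/(K-s_0)$. This function is nonnegative and equals $1$ on $\DD_K(x)$. For $0\le t\le\sqrt\ell$, let $E_{v,t}$ be the image of $E_v$ under the shift
\[(h,\psi)\mapsto\big(h-t\chi,\ \psi+t\,G_{B_x}(\cdot,v)/\sigma_v^2\big).\]
The shift fixes $\xi_v$, does not increase any other value of $\xi$, and increases $y_x$ by $t$. Hence
\[E_{v,t}\subset\{v^*=v,\ |y_{x^*}-t|\le r\}.\]
By the Cameron--Martin formula,
\[\pp(E_{v,t})=\E\Big[\I_{E_v}\exp\Big(t\,\frac{h_K(x)-h_{s_0}(x)}{K-s_0}-t\,\frac{\psi_v}{\sigma_v^2}-\frac{t^2}{2(K-s_0)}-\frac{t^2}{2\sigma_v^2}\Big)\Big].\]
On $E_v$ the first fraction is at least $2-Cr/\ell$. So the exponent is at least $-Ctr/\ell-Ct^2/\ell\ge-C$, and $\pp(E_{v,t})\ge c\,\pp(E_v)$. The events $E_{v,t}$ with $v\in\cS$ and $t\in3r\Z\cap[0,\sqrt\ell]$ are disjoint. Therefore $\sum_v\pp(E_v)\le Cr/\sqrt\ell=C\ell^{-1/6}$.
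\end{proof}

\section{Convergence of the maximum: proof of Theorem \ref{t:full}}
\subsection{A uniform law of large numbers}
Write $\Xi_x=\Xi(y_x,W_x)$ and $Y_s(x)=A+2s-h_s(x)$. Define
\begin{equation}\label{e:zk}
z_k(x)=\e^{\gamma h_k(x)-\gamma^2k/2}\int_0^{Y_k(x)^+}\e^{-2(2-\gamma)t}\ud t,\qquad\cL_k(f)=\E\exp\Big(-\int_U\e^{-\gamma f(x)}z_k(x)\ud x\Big).
\end{equation}
For given $k$, these quantities do not depend on $N$ or $L$.

\begin{lemma}\label{l:lln}
We have $\big|\E\exp(-\sum_{x\in\X}\Xi_x)-\cL_k(f)\big|\le C\e^{-A}$.
\end{lemma}
\begin{proof}
\emph{Step 1: Conditional first moments.}
Let $J=\lfloor K-w\rfloor$. For integers $s_0\le j\le J$ put
\[\Xi_x^j=\Xi_x\,\I\{Y_s(x)>0\text{ for all }s\in[j,K]\}.\]
A Brownian bridge of duration $t$ from $z>0$ to $z'>0$ stays positive with probability $1-\e^{-2zz'/t}$. With \eqref{e:indep}, this gives
\begin{equation}\label{e:first}
\e^{2K}\,\E[\Xi^j_x\mid\F_{j,x}]=\int\frac{p_{K-j}(\theta K-a)}{p_K(\theta K)}\cdot\frac{1-\e^{-2\alpha Y_j(x)^+}}{2(2-\theta)}\,\nu(\mathrm dy),
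\end{equation}
where $a=h_j(x)-f(x)$ and $\alpha=\big((2-\theta)K+A-f(x)\big)/(K-j)$. The first factor equals
\begin{equation}\label{e:ratio}
\sqrt{\frac K{K-j}}\,\exp\Big(\theta a-\frac{\theta^2j}2-\frac{(a-\theta j)^2}{2(K-j)}\Big).
\end{equation}
We have $K/(K-j)\le j+1$. On $I'$ we also have $\gamma/2\le\theta\le2$ and $(2-\theta)K\ge r/2$. So \eqref{e:first} is at most
\[Cj^{3/2}\,Y_j(x)^+\int\e^{\theta h_j(x)-\theta^2j/2}\,\nu(\mathrm dy).\]
Taking the expectation, or using $2\theta-\theta^2/2\le2$, we obtain
\begin{align}
\E\,\Xi_x^j&\le C\e^{-2K}j^{3/2}(A+j),\label{e:m1}\\
\E[\Xi^j_x\mid\F_{j,x}]&\le C\e^{2A-2(K-j)}j^{3/2}\,Y_j(x)^+\e^{-\gamma Y_j(x)/2}.\label{e:m2}
\end{align}

\emph{Step 2: Truncation.}
Let
\[\tilde\Xi_x=\Xi^k_x\,\I\{Y_j(x)\ge\log^2j\text{ for all integers }j\in[k,J]\},\]
and let $\iota_x$ be the indicator that $Y(x)>0$ on $[s_0,k]$. Condition on $Y_{s_0}(x)$, on $Y_K(x)$, on $W_x$ and on positivity on $[s_0,K]$. Then $Y(x)$ is a three-dimensional Bessel bridge, that is, the modulus of a Brownian bridge in $\R^3$ with a random endpoint. Bounding a Gaussian density by its maximum, we see that $Y_j(x)<\log^2j$ has conditional probability at most $C(j\wedge(K-j))^{-3/2}\log^6j$. The sum of these terms over $k\le j\le J$ is at most $Ck^{-1/3}$. By \eqref{e:m1} with $j=s_0$,
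\begin{equation}\label{e:L1}
\E\sum_x\iota_x(\Xi^k_x-\tilde\Xi_x)\le CAk^{-1/3}.
\end{equation}

\emph{Step 3: Second moment.}
By \eqref{e:m2}, for $k\le j\le J$,
\begin{equation}\label{e:m3}
\E[\tilde\Xi_x\mid\F_{j,x}]\le C\e^{2A-2(K-j)}j^{-10}.
\end{equation}
Let $\bar\Xi_x=\E[\tilde\Xi_x\mid\F_{k,x}]$, which is a function of $h_k(x)$, and let $D_x=\tilde\Xi_x-\bar\Xi_x$. If $|x-x'|>2\e^{-k}$, then $D_{x'}$ is $\F_{k,x}$-measurable, so $\E D_xD_{x'}=0$. For the other pairs we use $D_xD_{x'}\le\tilde\Xi_x\tilde\Xi_{x'}+\bar\Xi_x\bar\Xi_{x'}$.

Suppose that $2\e^{-j}<|x-x'|\le2\e^{-j+1}$ with $k<j\le J$. There are at most $C\e^{4K-2j}$ such pairs. We have $\tilde\Xi_{x'}\le\Xi^j_{x'}$, and $\Xi^j_{x'}$ is $\F_{j,x}$-measurable. By \eqref{e:m1} and \eqref{e:m3}, the sum of $\E\tilde\Xi_x\tilde\Xi_{x'}$ over these pairs is at most $C\e^{2A}j^{-7}$. The same two bounds with $j=k$ show that the terms $\E\bar\Xi_x\bar\Xi_{x'}$ contribute at most $C\e^{2A}k^{-7}$ in total. Finally, since $\Xi\le\tau$, the sum of $\E\tilde\Xi_x\tilde\Xi_{x'}$ over $|x-x'|\le2\e^{-J}$ is at most $C\tau\e^{2w}k^{5/2}\le1/n$. Hence
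\begin{equation}\label{e:L2}
\E\Big(\sum_xD_x\Big)^2\le C\e^{2A}k^{-6}.
\end{equation}

\emph{Step 4: Conclusion.}
On $\mathcal B_A$ we have
\[\sum_x\Xi_x-\sum_x\E[\Xi^k_x\mid\F_{k,x}]=\sum_xD_x+\sum_x\iota_x(\Xi^k_x-\tilde\Xi_x)-\sum_x\E[\iota_x(\Xi^k_x-\tilde\Xi_x)\mid\F_{k,x}].\]
By \eqref{e:L1} and \eqref{e:L2}, the right side has $L^1$ norm at most $C\e^{-A}$. On $\mathcal B_A$ we also have $|h_k(x)|\le3k$. Write $1-\e^{-2\alpha Y}=2\alpha\int_0^Y\e^{-2\alpha t}\ud t$. Then \eqref{e:first}, \eqref{e:ratio} and \eqref{e:k} give
\[\E[\Xi^k_x\mid\F_{k,x}]=(1+O(1/k))\,\e^{-2K}\e^{-\gamma f(x)}z_k(x)\qquad\text{on }\mathcal B_A .\]
The set $\X$ is a grid of mesh $\e^{-K}$. Since $\E z_k(x)\le Ck$ and $\E|z_k(x)-z_k(x')|\le\e^{Ck}|x-x'|^{1/2}$, the Riemann sum is within $1/n$ of $\int_U\e^{-\gamma f}z_k$ in $L^1$. Multiplying $z\ge0$ by $1+O(1/k)$ changes $\e^{-z}$ by $O(1/k)$. The claim now follows from Lemma \ref{l:barrier}.
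\end{proof}

\subsection{Self-averaging of the environment}
\begin{lemma}\label{l:quenched}
For each $N$, $L$ and $f$ there is an event of $\PP$-probability at most $N^{-2}$ such that every good $\A$ outside this event satisfies
\[\big|\pp\big(\varphi^{ND}_v\le m+f(v/N)\text{ for all }v\in NU\cap\CC_\infty\big)-\cL_k(f)\big|\le C\e^{-A}.\]
\end{lemma}
\begin{proof}
\emph{Step 1: A product formula.}
With the convention $0/0=0$, put
\[\hat q_x=q_x(b+y_x,W_x)\,\frac{\Xi_x}{F(b+y_x,W_x)},\qquad\Psi=\E\prod_{x\in\X}(1-\hat q_x).\]
Given $h$, the events that $\hat\xi$ exceeds $m+f(x)$ somewhere in $\cS_x$ are independent, with probabilities $q_x(b+y_x,W_x)\ge\hat q_x$. By Lemma \ref{l:trunc}, equality holds for regular $x$. So $\Psi$ lies between the probability that there is no exceedance and the probability that there is none in a regular box. By \eqref{e:err} and Lemma \ref{l:argmax}, for good $\A$,
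\begin{equation}\label{e:sandwich}
\pp\big(\xi_v\le m+f(x_v)-\tfrac1n\ \forall v\in\cS\big)-\tfrac1n\le\Psi\le\pp\big(\xi_v\le m+f(x_v)+\tfrac1n\ \forall v\in\cS\big)+C\e^{-A}.
\end{equation}

\emph{Step 2: Concentration of $\Psi$.}
The environments in different boxes are independent, and $\EE\hat q_x=\Xi_x\le\tau$. By Lemma \ref{l:lln},
\[\EE\Psi=\E\prod_x(1-\Xi_x)=\cL_k(f)+O(\e^{-A}).\]
Let $c_x=\E\hat q_x$, a function of the environment in $B_x$. Since $\theta\ge\gamma/2$ on $I'$, we have $c_x\le\pp(y_x\in I')\le N^{-c}$. The density of $y_x$ on $I'$ is at most $Cp_K(\theta K)\le CK\e^{-2K}\varpi$, so $\sum_x\EE c_x\le Cn$.

Let $\Psi_x$ be defined like $\Psi$, with the factor at $x$ omitted. It does not depend on the environment in $B_x$, and $0\le\Psi_x-\Psi\le c_x$. Reveal the boxes one at a time. The martingale increment of $\Psi$ at $x$ is that of $\Psi-\Psi_x$. It is therefore bounded by $N^{-c}$, and its conditional variance is at most $\EE c_x^2\le N^{-c}\EE c_x$. Freedman's inequality \cite{Fr75} gives
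\[\PP(|\Psi-\EE\Psi|>1/n)\le\exp(-N^{c/2}).\]
We apply this to all $L^2$ offsets, to both choices of $\X$, and with $f\pm3/n$ in place of $f$. This defines the exceptional event.

\emph{Step 3: Back to $\varphi^{ND}$.}
We have $|f(v/N)-f(x_v)|\le1/n$ and $\cL_k(f\pm3/n)=\cL_k(f)+O(1/n)$. So Lemma \ref{l:compare} and \eqref{e:sandwich} give the asserted estimate with $\cS$ in place of $NU\cap\CC_\infty$, for every offset and both choices of $\X$.

The boxes contained in $NU$ yield the upper bound on the probability in the lemma. For the lower bound, use the boxes that meet $NU$ and average over the offset. The maximizer of $\varphi^{ND}_v-f(v/N)$ over $NU\cap\CC_\infty$ does not depend on the offset. It lies in $\cS$ for all but a fraction $C\delta\le C/k$ of the offsets.
\end{proof}

\subsection{Convergence in distribution}
\begin{proof}[Proof of Theorem \ref{t:full}]
\emph{Step 1: Compact subsets.}
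Let $c_\gamma=1/(4-2\gamma)$ for $\gamma<2$, and $c_2=1$. We claim that, as $k\to\infty$,
\begin{equation}\label{e:zlim}
\int_U\e^{-\gamma f}z_k\ud x\longrightarrow c_\gamma\int_U\e^{-\gamma f}\ud Z^D_\gamma\quad\text{in probability.}
\end{equation}
For $\gamma<2$, the integral in the definition of $z_k$ is $c_\gamma(1-\e^{-2(2-\gamma)Y_k^+})$. Under the measure tilted by $\e^{\gamma h_k(x)}$, the variable $Y_k(x)$ tends to infinity in probability, uniformly in $x\in U$. So the exponential term is negligible in $L^1$. For $\gamma=2$, on $\mathcal B_A$ we have $z_k=(2k-h_k)\e^{2h_k-2k}+A\e^{2h_k-2k}$. The last term is negligible because $A=o(\sqrt k)$. In both cases \eqref{e:zlim} follows from \eqref{e:LQG} and the facts stated after it.

Choose admissible $L=L(N)$ and $k=k(N)\to\infty$, and put $m_N=m+\gamma^{-1}\log c_\gamma$. By Lemma \ref{l:quenched} and the Borel--Cantelli lemma, for fixed $D$, $U$ and $f$ we have almost surely
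\begin{equation}\label{e:local}
\pp\big(\varphi^{ND}_v\le m_N+f(v/N)\ \forall v\in NU\cap\CC_\infty\big)\longrightarrow\E\exp\Big(-\int_U\e^{-\gamma f}\ud Z^D_\gamma\Big).
\end{equation}
The sequence $m_N$ is the same for both choices of $D$.

\emph{Step 2: The boundary.}
Let $D'=(-1,2)^2$ and $U_\ep=[0,1]^2\setminus(\ep,1-\ep)^2$, and extend $\varphi^N$ by zero. By the Markov property, $\varphi^{ND'}$ is the sum of $\varphi^N$ and an independent centered Gaussian field. The latter is nonnegative at the maximizer of $\varphi^N$ over $NU_\ep$ with probability at least $1/2$. Applying \eqref{e:local} in $D'$, we get
\[\limsup_{N\to\infty}\pp\Big(\max_{NU_\ep\cap\CC_\infty}\varphi^N>m_N+t\Big)\le2\Big(1-\E\exp\big(-\e^{-\gamma t}Z^{D'}_\gamma(U_\ep)\big)\Big).\]
The right side tends to $0$ with $\ep$. Together with \eqref{e:local} for $D=(0,1)^2$ and $U=[\ep,1-\ep]^2$, this proves \eqref{e:full} almost surely for a countable dense set of $f$. Monotonicity in $f$ extends it to all continuous $f$.

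\emph{Step 3: The centering for $\kappa\le2$.}
The lower bound in \eqref{e:mN} is \eqref{e:mlow}. For good $\A$ we have $\Var\varphi^N_v\le G_{ND'}(v,v)\le n+\T_v+C$. So \eqref{e:moment} gives
\[\pp(\max\varphi^N>m_N)\le C\exp\big(-\gamma m_N+(2+\gamma^2/2)n+\omega_N\big).\]
The left side has a positive limit, and the upper bound follows.

\emph{Step 4: The centering for $\kappa>2$.}
Let $L_i=2^{2^{2^i}}$, $\ell_i=\log L_i$ and $b_i=b(L_i)-2\ell_i$. Every large $N$ admits some $L_i$ in \eqref{e:param}, and we take $L(N)$ of this form. The value of $m$ obtained from $L_i$ is
\[m^{(i)}=2n-\tfrac34\log n+b_i+O(n^{-2/3}).\]
It remains to show that $b_i$ converges.

Take $N=\lceil\exp(\ell_i^7)\rceil$ and $k=\lfloor\log\ell_i\rfloor$. Then both $L_i$ and $L_{i+1}$ are admissible, with the same $k$. Fix a square $U$, and let $t=1\wedge|m^{(i+1)}-m^{(i)}|$. Apply Lemma \ref{l:quenched} to the smaller of the two centerings with $f=t$, and to the larger one with $f=0$. Some environment satisfies both conclusions. Since the first probability is at most the second, we obtain
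\[\cL_k(t)\le\cL_k(0)+C\e^{-A}.\]
By \eqref{e:zlim}, $\int_Uz_k$ converges to a positive finite limit. Hence $\cL_k(t)-\cL_k(0)\ge ct$ for all $t\in[0,1]$ and all large $k$. It follows that $|b_{i+1}-b_i|\le C\e^{-A}\le C\e^{-c\sqrt i}$, which is summable.
\end{proof}

\section{Resistance estimates on percolation clusters, and proof of Theorem \ref{t:rate}}\label{s:rate}
If $p=1$, then \eqref{e:diag} and Rayleigh monotonicity give $\T_0\le C\log(2\Rs_0)$, so $\kappa=\infty$. From now on $p<1$. We write $R_S(x,y)$ for the effective resistance in a finite connected network $S$, and put
\[\bar\kappa=\limsup_{t\to\infty}-\frac1t\log\PP(0\in\CC_\infty,\ \T_0\ge t).\]
Join two faces of $\Z^2$ if they share a closed edge, and call the resulting components \emph{holes}. These are the clusters of a subcritical percolation. We use three standard facts.
\begin{enumerate}
\item[(P1)] With positive probability, a boundary vertex of a half-plane is joined to infinity inside the half-plane \cite[Chapters 7 and 11]{G99}.
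\item[(P2)] With probability at least $1-C\e^{-cR}$, a $4R\times R$ rectangle has $cR$ edge-disjoint open crossings in the long direction \cite[Theorem 11.1]{K82}.
\item[(P3)] The number of faces in the hole of a given face has an exponential tail \cite[Theorem 6.75]{G99}. By successive exploration, the size of the union of the holes of $j$ given faces is stochastically dominated by a sum of $j$ independent copies of this number.
\end{enumerate}
We also use that, for a fixed set $E$ of edges and an event $\mathcal E$, the configuration obtained by closing $E$ lies in $\mathcal E$ with probability at most $(1-p)^{-|E|}\PP(\mathcal E)$.

\subsection{Rewiring the clusters of a rectangle}
Let $Q\subset\Z^2$ be a rectangle with inner vertex boundary $\partial Q$. By a \emph{cluster of $Q$} we mean an open cluster of the subgraph induced by $Q$. Put
\[X(Q)=\sum_S\ \max_{x,y\in S\cap\partial Q}R_S(x,y),\]
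where $S$ runs over the clusters of $Q$ that meet $\partial Q$.

\begin{lemma}\label{l:rewire}
We have $\bar\kappa<\infty$. For $0<\lambda<\bar\kappa$ and every rectangle $Q$, we have $\EE\,\e^{\lambda X(Q)}\le\e^{C_\lambda|\partial Q|}$.
\end{lemma}
\begin{proof}
Fix the configuration in $Q$, and suppose that $X(Q)>0$. Choose a maximizing pair in each cluster that contributes to $X(Q)$, and choose an edge leaving $Q$ at each of these terminals. Number the terminals $z_1,\dots,z_{2j}$ in the cyclic order of these edges.

We first pair the terminals by arcs so that clusters and arcs form a single cycle. Begin with the arcs $(z_1z_2),(z_3z_4),\dots$, which form several cycles with the clusters. Scan these arcs in order, with $(z_1z_2)$ as the first current arc. Let $(z_az_{2i})$ be the current arc. If $(z_{2i+1}z_{2i+2})$ is on the same cycle, make it the current arc. If not, replace the two arcs by a new current arc $(z_az_{2i+2})$ and an \emph{inner} arc $(z_{2i}z_{2i+1})$. This merges the two cycles. At the end there is one cycle. The inner arcs join consecutive terminals, and the other arcs span disjoint intervals of terminals.

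Let ring $i$ be the boundary cycle of the rectangle $Q$ enlarged by $i$ in each direction. Route the inner arcs along ring 1 and the other arcs along ring 2, reaching the rings by straight segments. These paths are vertex-disjoint. Delete one of their edges on ring 2, and join its endpoints by outward edges to two neighboring vertices of ring 3. From there, follow ring 3 in opposite directions to reach two vertices $a,a'$, fixed in advance at equal heights on its left and right sides. Require these paths to be open, and all other edges that touch a ring to be closed. This has conditional probability at least $\e^{-C|\partial Q|}$. The clusters are now in series, so the resistance between $a$ and $a'$ is finite and at least $X(Q)$.

Fix $t>0$ with $\PP(X(Q)\ge t)>0$. Place $i$ copies of the construction in a row, joined by short insulated paths, with the first $a$ at the origin. Join the last $a'$ to infinity in the half-plane to its right. By (P1), with probability at least $c(\e^{-C|\partial Q|}\PP(X(Q)\ge t))^i$ we have $0\in\CC_\infty$ and $G_V(0,0)\ge it$ for every $V$ that contains the row. Take for $V$ the disc of radius $i^{2/s_*}$. By \eqref{e:diag}, we then have $\T_0\ge it-C\log i$, except on an event of probability $C\e^{-ci^2}$. Letting $i\to\infty$ gives
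\[\bar\kappa\,t\le C|\partial Q|-\log\PP(X(Q)\ge t).\]
This implies both claims.
\end{proof}

The last step also applies to a straight path with all adjacent edges closed. If $p_-=\PP(\A(e)=\Lambda^-)>0$, it gives
\begin{equation}\label{e:pipe}
\bar\kappa\le\Lambda^-\log\frac1{p_-(1-p)^2}.
\end{equation}

\subsection{Cutting a trap into beads}
Let $M=\lfloor t^{0.1}\rfloor$. A \emph{necklace} is a finite open cluster made of disjoint connected subgraphs $S_1,\dots,S_M$ (the \emph{beads}) and of $M-1$ further edges $\{y_j,x_{j+1}\}$ (the \emph{links}). We require that the terminals $x_j,y_j$ lie in $S_j$ and satisfy
\[R_{S_j}(x_j,y_j)\ge t/M-3t^{0.8}=(1-o(1))\,t/M .\]
We call the left side the resistance of the bead. Let $\cN_t$ be the event that there is a necklace with $x_1=0$.

\begin{lemma}\label{l:beads}
We have $\PP(0\in\CC_\infty,\ t\le\T_0\le t+1)\le\e^{o(t)}\PP(\cN_t)+C\exp(-ct^{1.1})$.
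\end{lemma}
\begin{proof}
Let $V$ be the disc of radius $t^{2/s_*}$ around $0$, and let $u=G_V(\cdot,0)$, extended by zero. We may assume that $\Rs_0\le t^{2/s_*}$. Then $t\le u(0)\le2t$ by \eqref{e:diag}. The function $u$ is the voltage of a unit current. So its energy is $u(0)$, and $|\nabla u|\le1/\Lambda^-$ on open edges. Since the current through every level is one, the edges inside $\{a<u<a'\}$ carry energy at most $a'-a$. By the Cauchy--Schwarz inequality, in any box of side $R$,
\begin{equation}\label{e:TV}
\sum_{e\text{ open}}|\nabla u(e)|\le CR\sqrt t .
\end{equation}

For $R=2^i\lceil t^{1.1}\rceil$ with $i\ge0$, consider the four $4R\times R$ rectangles that form the annulus $[-2R,2R]^2\setminus(-R,R)^2$, and the rectangle $[R,5R]\times[0,R]$. Outside an event of probability $C\exp(-ct^{1.1})$, all of them have the crossings described in (P2). By \eqref{e:TV}, each has a crossing on which $u$ varies by at most $C\sqrt t$. These crossings form a connected set, which leaves $V$ after $O(\log t)$ scales. Hence $u\le C\sqrt t\log t$ on a circuit around $0$ in the first annulus. By the maximum principle, the set $\{u>t^{0.6}\}$ lies inside this circuit.

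By \eqref{e:TV}, every interval of length $t^{0.8}$ in $[t^{0.6},t]$ contains a level, not a value of $u$, which is crossed by at most $Ct^{0.8}$ open edges. Choose such a level within $t^{0.8}$ below each of the numbers $jt/(M+1)$, $1\le j\le M+1$. Following the current, choose an open path from $0$ to $V^c$ along which $u$ strictly decreases. Close all edges that cross a chosen level, except the $M-1$ edges of the path that cross the intermediate levels.

Consider consecutive levels $a<a'$. The part of the path between them lies in one open component $S$ of $\{a<u<a'\}$. Its endpoints $x,y$ satisfy $u(x)-u(y)\ge a'-a-C$. By the Dirichlet principle,
\[R_S(x,y)\ge\frac{(a'-a-C)^2}{a'-a}\ge\frac tM-3t^{0.8}.\]
So these components are the beads of a necklace in the new configuration. We have closed at most $Ct^{0.9}$ edges in a box of side $Ct^{1.1}$. Summing over the possible sets of edges and over the positions of $x_1$ costs a factor $\e^{o(t)}$.
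\end{proof}

\subsection{The probability of a necklace}
\begin{lemma}\label{l:neck}
We have $\PP(\cN_t)\le\e^{-\bar\kappa t+o(t)}$.
\end{lemma}
\begin{proof}
Suppose that $\PP(\cN_t)\ge\e^{-\lambda't}$ along a sequence $t\to\infty$, where $0<\lambda'<\lambda<\bar\kappa$.

\emph{Step 1: Fixing the shape.}
Let $d_j$ be the diameter of $S_j$ in the maximum norm. By (P3) we may assume that the necklace lies in $[-t^2,t^2]^2$. Closing its links costs a factor $\e^{o(t)}$, and turns each $S_j$ into a finite cluster. The edge boundary of this cluster contains a closed dual circuit of length at least $d_j$, and each edge serves at most two beads. So some $M$ holes together have at least $\frac14\sum_jd_j$ faces. By (P3), for large $C_1$ the necklaces with $\sum_jd_j>C_1t$ have probability at most $\e^{-\lambda t}$.

There are $\e^{o(t)}$ choices of $(x_j,y_j,d_j)_{j\le M}$. Hence we can fix one with $\sum_jd_j\le C_1t$ such that the event $\mathcal E_t$ that there is a necklace with these data has probability at least $\e^{-\lambda't-o(t)}$. This event depends only on the edges in $[-Ct,Ct]^2$. Let $\PP_t=\PP(\,\cdot\mid\mathcal E_t)$.

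Order these edges. Let $\mathsf H_t(e)$ be the $\PP_t$-expectation of the relative entropy, with respect to the law of one conductance, of the $\PP_t$-law of $\A(e)$ given the earlier edges. By the chain rule, $\sum_e\mathsf H_t(e)=-\log\PP(\mathcal E_t)$. By the chain rule and convexity, the relative entropy of the marginal of $\PP_t$ on an edge set $E$ is at most $\sum_{e\in E}\mathsf H_t(e)$. So every bounded $X$ that depends only on $E$ satisfies
\begin{equation}\label{e:entropy}
\lambda\,\EE_tX\le\sum_{e\in E}\mathsf H_t(e)+\log\EE\,\e^{\lambda X}.
\end{equation}

\emph{Step 2: Limit objects.}
Take the polygonal line through $x_1,y_1,x_2,\dots,y_M$. At each of $x_j$ and $y_j$, add a horizontal and a vertical segment of length $2d_j$ centered there. Let $\Gamma_t$ be the resulting set, scaled by $1/t$. It is connected and has bounded length. Along a subsequence, $y_M/t$ converges, $\Gamma_t$ converges to a set $\Gamma$ in the Hausdorff metric, and
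\[\frac1M\sum_j\delta_{x_j/t}\to\varrho,\qquad\frac1t\sum_e\mathsf H_t(e)\,\delta_{e/t}\to\mathsf H\]
weakly, where edges are identified with their midpoints. Here $\varrho$ is a probability measure on $\Gamma$, and $\mathsf H(\R^2)\le\lambda'$. The set $\Gamma$ is compact and connected, and $\mathcal H^1(\Gamma)<\infty$ by Go\l\k{a}b's theorem. Hence $\Gamma$ has a tangent line at $\mathcal H^1$-almost every point; see \cite[Chapter 3]{F86}, and note that for a connected set an approximate tangent is a true one.

We will show that $\mu=\lambda\varrho-\mathsf H$ is a nonpositive measure. This contradicts $\lambda>\lambda'$.

\emph{Step 3: A bound at every point.}
Let $P=P(z,s)=z+[-s,s]\times[-2s,2s]$ and $Q=tP\cap\Z^2$. For each $\ep>0$, only boundedly many beads have $d_j\ge\ep t$. So on $\mathcal E_t$ the beads contained in $Q$ have total resistance at least $t\varrho(P^\circ)-o(t)$.

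Let $S$ be a cluster of $Q$ that contains a bead. From the first bead contained in $S$, follow the necklace backwards until reaching $\partial Q$ or $x_1$. From the last one, follow it forwards until reaching $\partial Q$ or $y_M$. We obtain $x,y\in S\cap(\partial Q\cup\{x_1,y_M\})$ such that
\begin{equation}\label{e:series}
R_S(x,y)\ge\text{the total resistance of the beads contained in }S.
\end{equation}
Cut $Q$ vertically into at most three disjoint rectangles $Q_i$, so that $x_1$ and $y_M$ lie in $\bigcup_i\partial Q_i$ if they lie in $Q$. Inside $S$, the points $x$ and $y$ are joined by a chain of distinct clusters of the $Q_i$ and of edges between these rectangles. By the triangle inequality for resistances and Rayleigh monotonicity, the sum over $S$ of the left sides of \eqref{e:series} is at most $\sum_iX(Q_i)+Cst$.

The variables $X(Q_i)$ are independent. So \eqref{e:entropy} and Lemma \ref{l:rewire} give $\lambda\varrho(P^\circ)\le\mathsf H(P)+Cs$. Applying this to slightly larger rectangles, we get
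\begin{equation}\label{e:dens1}
\mu(P(z,s))\le Cs\qquad\text{for all }z\text{ and }s>0.
\end{equation}

\emph{Step 4: A better bound at tangent points.}
Suppose that $\Gamma$ has at $z$ a tangent $\mathsf L$ with slope in $[-1,1]$, and that $z$ is not the limit of $x_1/t$ or of $y_M/t$. Fix a small $\ep>0$. If $s$ is small and $t$ is large, then $x_1,y_M\notin Q$, and $\Gamma_t\cap P(z,2s)$ is within vertical distance $2\ep s$ of $\mathsf L$. Because of the vertical segments in $\Gamma_t$, every bead with a terminal in $Q$ then has $d_j\le2\ep st$. A cluster of $Q$ that contains a bead meets only beads with a terminal in $Q$. So it lies in the strip
\[\Sigma=\{v\in Q:v\text{ is within vertical distance }6\ep st\text{ of }t\mathsf L\}.\]
Let $X_\Sigma$ be the part of the sum $X(Q)$ that comes from clusters contained in $\Sigma$. By \eqref{e:series}, we have $X_\Sigma\ge t\varrho(P^\circ)-o(t)$ on $\mathcal E_t$.

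The strip meets $\partial Q$ only on the vertical sides, and $X_\Sigma$ depends only on the edges of $Q$ that touch $\Sigma$. Stack $\lfloor1/\ep\rfloor$ vertical translates of $\Sigma$, with no edge touching two of them, in a rectangle $Q'$ of the same width and of height at most $Cst$. Then $X(Q')$ dominates a sum of $\lfloor1/\ep\rfloor$ independent copies of $X_\Sigma$. Lemma \ref{l:rewire} therefore gives $\log\EE\,\e^{\lambda X_\Sigma}\le C\ep st$. By \eqref{e:entropy} we get $\lambda\varrho(P^\circ)\le\mathsf H(P)+C\ep s$ for all small $s$. Hence
\begin{equation}\label{e:dens2}
\limsup_{s\to0}\mu(P(z,s))/s\le0 .
\end{equation}
For steeper tangents the same holds with the coordinates exchanged.

\emph{Step 5: Conclusion.}
The positive part $\mu^+$ is carried by $\Gamma$. By the Besicovitch differentiation theorem, $\mu(P(z,s))/\mu^+(P(z,s))\to1$ as $s\to0$ at $\mu^+$-almost every $z$, and likewise with the coordinates exchanged. By \eqref{e:dens1}, the upper one-dimensional density of $\mu^+$ is thus at most $C$ at $\mu^+$-almost every point. If this density is at most $a$ on a set $B$, then $\mu^+(B)\le Ca\,\mathcal H^1(B)$ \cite[Theorem 6.9]{M95}. So $\mu^+$ does not charge $\mathcal H^1$-null sets, and Step 4 applies at $\mu^+$-almost every point. By \eqref{e:dens2}, the density vanishes $\mu^+$-almost everywhere. Since $\mathcal H^1(\Gamma)<\infty$, the same theorem gives $\mu^+=0$.
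\end{proof}

\subsection{Proofs of Theorem \ref{t:rate} and Corollary \ref{c:ex}}
\begin{proof}[Proof of Theorem \ref{t:rate}]
We first bound $\PP(\cN_t)$ directly. On $\cN_t$, the cluster of $0$ is finite and contains a vertex $y$ at graph distance at least $d=\Lambda^-t/2$ from $0$. If $|y|_1\ge\ep d$, then a closed dual circuit of length at least $\ep d$ surrounds $0$.

Otherwise, take a shortest lattice path from $0$ to $y$, and consider the holes of the at most $2\ep d$ faces that border its edges. Follow the path, and go along the boundary of a hole whenever it blocks the way. This produces an open path from $0$ to $y$ that uses only sides of faces of these holes. So they contain at least $d/4$ faces.

For small $\ep$, both alternatives have probability at most $C\e^{-cd}$ by (P3). If $p$ is close to $1$, counting lattice animals shows that a given hole has more than $i$ faces with probability at most $(C(1-p))^i$, with an absolute constant $C$. Taking $\ep=1/100$, we then get $\PP(\cN_t)\le(1-p)^{cd}$ for large $t$, with an absolute constant $c$.

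Sum the estimate of Lemma \ref{l:beads} over $t,t+1,\dots$. The bounds just proved show that $\bar\kappa>0$, and that $\bar\kappa\ge c\Lambda^-\log\frac1{1-p}$ for $p$ close to $1$. Lemma \ref{l:neck} shows that $\PP(0\in\CC_\infty,\T_0\ge t)\le\e^{-\bar\kappa t+o(t)}$. So the limit exists and equals $\bar\kappa$, which is finite by Lemma \ref{l:rewire}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ex}]
We drop the normalization $2\pi\oA=1$. The bound \eqref{e:pipe} is invariant under scaling.

(i) By \eqref{e:pipe} we have $\kappa<9.3$. For $\oA$ we use the standard variational formula (see \cite{B11})
\[\oA=\inf_\zeta\EE\sum_{i=1,2}\A(\{0,e_i\})\big(\I_{\{i=1\}}+\zeta(e_i)-\zeta(0)\big)^2,\]
where $\zeta$ runs over bounded stationary fields. To each face assign the midpoint of the range of heights of the faces in its hole. Write this number as the height of the face plus $\chi$. Its rotated gradient $\mathsf j$ is a stationary divergence-free flow with mean $e_1$, which vanishes on closed edges. Thus $\EE[\mathsf j\cdot(e_1+\nabla\zeta)]=1$, and the Cauchy--Schwarz inequality gives
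\[1/\oA\le\EE|\mathsf j|^2=1+\EE|\nabla\chi|^2\le1+8\,\EE\chi^2 .\]
If the integer $2|\chi|$ is at least $i$, then a closed self-avoiding dual path of length $i$ starts at the face. This has probability at most $4\cdot3^{i-1}100^{-i}$. Hence $4\EE\chi^2<0.05$, and $4\pi\oA\ge4\pi/1.1>11>\kappa$.

(ii) Let $0.9\le p<1$ and $0<\lambda\le1$. Let $\A(e)$ take the values $0,\lambda,1$ with probabilities $1-p$, $1/4$, $p-1/4$. By Rayleigh monotonicity, $c\le\oA\le1$ with an absolute constant $c$. By \eqref{e:pipe},
\begin{equation}\label{e:ex}
\kappa\le\lambda\log\frac4{(1-p)^2}.
\end{equation}
Fix $p$ so close to $1$ that $\kappa>4\pi$ at $\lambda=1$. For small $\lambda$ we have $\kappa<4\pi\oA$. By \eqref{e:diag}, $\kappa$ is also the decay rate of $\PP(0\in\CC_\infty,\,G_V(0,0)\ge t)$, where $V$ is a disc whose radius is a large power of $t$. So, by Rayleigh monotonicity, replacing $\lambda$ by $\lambda'>\lambda$ multiplies each of $\kappa$ and $\oA$ by a factor in $[1,\lambda'/\lambda]$. Both are thus continuous in $\lambda$, and equality $\kappa=4\pi\oA$ holds for some $\lambda$.

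(iii) Since $\oA\le\Lambda^+$, Theorem \ref{t:rate} gives $\kappa>4\pi\oA$ whenever $1-p<\e^{-C\Lambda}$. Conversely, let $\Lambda$ be large, and take the law in (ii) with $\lambda=1/\Lambda$ and $1-p=\e^{-c\Lambda}$. If $c$ is small, \eqref{e:ex} gives $\kappa<4\pi\oA$. Both bounds now follow from Theorem \ref{t:full}. For bounded $\Lambda$, the upper bound on $1-p_\Lambda$ follows from $p_\Lambda\ge1/2$.
\end{proof}

\end{document}
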